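\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
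\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}\par\smallskip}

\title[H\"older stability for the fractional wave equation]{The Calder\'on problem for the fractional wave equation: H\"older stability in almost every domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a potential in the fractional wave equation from one exterior source and one exterior receiver, both at a positive distance from the domain. We prove that in almost every $C^r$ domain this single scalar signal determines smooth compactly supported potentials with H\"older stability, up to an error that decays like a power of the observation time. A corresponding increasing stability estimate holds for the time-harmonic equation. Both estimates fail in the ball. The same method shows that in almost every $C^r$ domain the Dirichlet eigenvalues of $-\Delta+q$, with no further data, determine every smooth real potential $q$. The results hold in all dimensions $n\ge2$ and for all fractional orders $s\in(0,1)$.
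\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the stability of the inverse potential problem for the fractional wave equation when only one source and one receiver are available. Let $n\ge2$ and $s\in(0,1)$. Fix nonzero, nonnegative functions $f,\tilde f\in C_c^\infty(\R^n)$, the source and the receiver, and put $W:=\supp f\cup\supp\tilde f$. Let $\Omega\subset\R^n$ be a bounded domain with $\overline\Omega\cap W=\emptyset$, and let $\Omega_e:=\R^n\setminus\overline\Omega$. For a real potential $q=q(x)$, consider
\begin{equation}\label{eq:wave}
\begin{cases}
(\p_t^2+(-\Delta)^s+q)u=0&\text{in }\Omega\times(0,T),\\
u=t^2f(x)&\text{in }\Omega_e\times(0,T),\\
u=\p_tu=0&\text{in }\R^n\times\{0\}.
\end{cases}
\end{equation}
The measurement is the function of one variable
\[
y_q(t):=\int_{\R^n}\tilde f(x)\,(-\Delta)^su(x,t)\,dx,
\]
which is a very small part of the exterior \emph{Dirichlet-to-Neumann} (DN) map.

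The fractional Calder\'on problem was introduced by Ghosh, Salo and Uhlmann \cite{GSU}. Its uniqueness properties are much stronger than those of the classical problem, see \cite{GRSU}, but its stability is logarithmic \cite{RS20} and no better \cite{RS18}. Kow, Lin and Wang \cite{KLW} obtained uniqueness and logarithmic stability for the fractional wave equation, together with exponential instability in the unit ball for a fixed $T$. For later work on nonlocal wave equations we refer to \cite{LTZ} and the references therein. Since the classical wave equation has H\"older stability for large $T$, these results suggest that nonlocality itself causes the severe ill-posedness. We show that for long observation times this is not so: the ball is exceptional.

\begin{defi}[Almost every domain]\label{def:ae}
Let $r\ge2$ be an integer and $\beta:=r+n+1$. Given a bounded $C^r$ domain $\Omega_0\subset B_{L_0}$ and $c_0>0$, let
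\[
\Xi(x):=c_0\sum_{k\in\Z^n}\la k\ra^{-\beta}\Big(g_k\cos\frac{k\cdot x}{L_0}+g_k'\sin\frac{k\cdot x}{L_0}\Big),
\]
where $g_k,g'_k$ are independent standard Gaussian vectors in $\R^n$. A property holds for \emph{almost every $C^r$ domain} if, for every choice of $\Omega_0,L_0,c_0$, it holds for $\Omega=(\Id+\Xi)\Omega_0$ almost surely on the event $\|\nabla\Xi\|_{L^\infty}<1$.
\end{defi}

The series converges in $C^r$ almost surely. The definition is a form of prevalence \cite{HSY}, and such a property holds in particular on a $C^r$-dense set of domains. For a compact set $Q$, we write
\[
\cQ(Q,m,M):=\{q\in C^m(\R^n;\R):\ \supp q\subset Q,\ \|q\|_{C^m}\le M\}.
\]
Our first main result is the following.

\begin{thm}[H\"older stability]\label{thm:wave}
There is $r_0=r_0(n,s)$ such that, for $r\ge r_0$, almost every $C^r$ domain $\Omega$ with $\overline\Omega\cap W=\emptyset$ has the following property. For each compact $Q\subset\Omega$ there are $m\in\mathbb N$ and $\alpha>0$, and for each $M$ there is $C$, such that
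\begin{equation}\label{eq:main1}
\|q_1-q_2\|_{L^\infty(\Omega)}\le C\big(\|y_{q_1}-y_{q_2}\|_{L^\infty(0,T)}^\alpha+T^{-\alpha}\big)
\end{equation}
for all $T>0$ and all nonnegative $q_1,q_2\in\cQ(Q,m,M)$.
\end{thm}

The exceptional set of domains does not depend on the potentials. To find $q$ within an error $\delta$, it thus suffices to record one signal with an accuracy and for a time that are both polynomial in $1/\delta$.

The second main result concerns the time-harmonic problem
\begin{equation}\label{eq:harm}
((-\Delta)^s+q-\kappa^2)v=0\ \text{ in }\Omega,\qquad v=f\ \text{ in }\Omega_e.
\end{equation}
For $s=1$, stability improves as the frequency grows \cite{INUW}. The authors of \cite[Section 1]{KLW} asked whether such \emph{increasing stability} holds for \eqref{eq:harm}, and their time-domain results led them to expect that it does not. For data on a band of frequencies, it does hold in almost every domain. Put $\tilde y_q(\kappa):=\int\tilde f(-\Delta)^sv\,dx$ and
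\[
\mathcal E(\kappa):=\int_0^\kappa\min\{1,|\tilde y_{q_1}(\kappa')-\tilde y_{q_2}(\kappa')|\}\,d\kappa'.
\]
The truncation takes care of the poles at the Dirichlet eigenvalues.

\begin{thm}[Increasing stability]\label{thm:harm}
In the setting of Theorem~{\rm\ref{thm:wave}}, and without the sign condition on $q_1,q_2$,
\begin{equation}\label{eq:main2}
\|q_1-q_2\|_{L^\infty(\Omega)}\le C\big(\mathcal E(\kappa)^\alpha+\kappa^{-\alpha}\big)\quad\text{for all }\kappa>0.
\end{equation}
\end{thm}

The closest earlier results are the following. Covi, de Hoop and Salo \cite{CdHS} developed geometrical optics for the fractional Helmholtz equation. They proved H\"older stability for $s\ge1/2$, with a variable refraction index, from the Cauchy data on the whole exterior at all high frequencies. Qiu, Xu and Zhao \cite{QXZ} proved increasing stability for scattering in $\R^3$ for all $s\in(0,1)$, using all incident directions and receivers on an enclosing sphere. In both works one can send a high-frequency wave along any ray and observe it afterwards. Exterior Dirichlet data on a remote set give no such access. As far as we know, Theorems \ref{thm:wave} and \ref{thm:harm} are the first H\"older estimates for an infinite-dimensional smoothness class from remote exterior data, even if the full DN map on an open set is allowed.

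The third result shows that ``almost every'' cannot be replaced by ``every''.

\begin{thm}[Exponential instability]\label{thm:ball}
Let $\Omega=B_1$, $m\in\mathbb N$ and $M>0$. There are $c,C>0$ such that, for each $l\in\mathbb N$, there exist nonnegative $q_1,q_2\in\cQ(\overline{B_{1/2}},m,M)$ with $\|q_1-q_2\|_{L^\infty}\ge cl^{-m}$ and
\[
\|y_{q_1}-y_{q_2}\|_{L^\infty(0,T)}\le C(1+T^2)e^{-cl},\qquad\mathcal E(\kappa)\le C(1+\kappa)e^{-cl}
\]
for all $T,\kappa>0$. In particular, \eqref{eq:main1} and \eqref{eq:main2} fail in the ball for every $\alpha>0$.
\end{thm}

For the local counterpart $s=1$, our method applies to the eigenvalues alone.

\begin{thm}[Global uniqueness from one spectrum]\label{thm:spec}
There is $r_0=r_0(n)$ such that, for $r\ge r_0$, there is $m=m(n,r)$ for which almost every $C^r$ domain $\Omega$ has the following property. If $q_1,q_2\in C^m(\overline\Omega;\R)$ and the Dirichlet operators $-\Delta+q_1$ and $-\Delta+q_2$ have the same eigenvalues, counted with multiplicity, then $q_1=q_2$.
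\end{thm}

This is false on every interval \cite{PT}, and hence on every box. The multidimensional Borg--Levinson theorem \cite{NSU} also requires the normal derivatives of all eigenfunctions. Rigidity results from eigenvalues alone are known on certain closed manifolds, notably on negatively curved surfaces with simple length spectrum \cite{GK} and for classes of analytic potentials on tori \cite{ERT}. We do not know of an earlier example of a bounded Euclidean domain with the property in Theorem \ref{thm:spec}.

\begin{rmk}
In all these results the domain is known. The exponent $\alpha$ given by the proof is very small, and $m$ is much larger than $r$. We make no claim about a fixed time $T$, a single frequency $\kappa$, or $C^\infty$ domains.
\end{rmk}

Let us describe the proof. A remote source produces a smooth forcing term in $\Omega$. This term is incompatible with the Dirichlet condition, so it excites the boundary at all frequencies. A small oscillation of $\p\Omega$ near a point acts as a diffraction grating and sends a wave along a chosen chord. A second grating, at the other end of the chord, couples this wave back to the receiver. The mixed second derivative of the data with respect to the two gratings therefore detects the integral of $q$ over the chord, and chords of different lengths are told apart by varying the frequency. A random boundary contains all these gratings, with polynomially small amplitudes. It follows that two given potentials have nearly equal data at wave number $K$ only with probability $\exp(-cK^\eta)$. This is small enough for a union bound over a net of smooth potentials.

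The combination of nets with small-ball estimates is familiar from embedding theorems \cite{HK}, and we use the decoupling inequality of \cite{CTV}. The physical idea that an irregular cavity can replace an array of sensors goes back to one-channel time reversal \cite{DF}. In the single-measurement results \cite{HLO,FK} many experiments are instead encoded in one source, and the wave is recorded on the whole boundary.

The paper is organized as follows. Section \ref{sec:forward} treats the forward problem and its dependence on the domain. Section \ref{sec:random} contains the probabilistic argument, and Section \ref{sec:high} the high-frequency analysis. Theorems \ref{thm:wave} and \ref{thm:harm} are proved in Section \ref{sec:stab}, Theorem \ref{thm:spec} in Section \ref{sec:spec}, and Theorem \ref{thm:ball} in Section \ref{sec:ball}. Appendix \ref{app} contains an auxiliary estimate.

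\section{The forward problem}\label{sec:forward}

\subsection{The data}
Fix $\Omega_0$, a compact set $Q$ and $M_0\ge2$. We call $\Omega=(\Id+X)\Omega_0$ \emph{$M_0$-admissible} if
\begin{gather}
\|X\|_{C^r}\le M_0,\qquad\|\nabla X\|_{L^\infty}\le1-1/M_0,\label{eq:adm1}\\
\dist(\Omega,W)\ge1/M_0,\qquad\dist(Q,\R^n\setminus\Omega)\ge1/M_0.\label{eq:adm2}
\end{gather}
All estimates below are uniform over admissible domains and over $q\in\cQ(Q,r,M)$. Each construction uses a number of derivatives that is bounded in terms of $n$ and $s$, and $r_0$ is taken larger than this number.

The pairing $\la\cdot,\cdot\ra$ is bilinear, and $\|\cdot\|$ is the $L^2$ norm on $\Omega$ or $\p\Omega$. Let $d$ be the signed distance to $\p\Omega$, positive inside. Let $\nu$ be the outer normal and $X_\nu:=X\cdot\nu$. We fix $t_0\in(0,1)$, depending on $\Omega_0$ and $M_0$, such that $\{|d|\le4t_0\}$ is a regular collar disjoint from $Q\cup W$.

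Let $H_q$ be the self-adjoint realization of $(-\Delta)^s+q$ in $\Omega$ with zero exterior values. The functions $b:=-(-\Delta)^sf$ and $\tilde b:=-(-\Delta)^s\tilde f$ are positive and real analytic outside $W$. Put
\[
\cM_q(\lambda):=\la(H_q-\lambda)^{-1}b,\tilde b\ra.
\]
Subtracting the exterior data in \eqref{eq:wave} and \eqref{eq:harm}, we find that, up to terms independent of $q$,
\begin{equation}\label{eq:data}
\tilde y_q(\kappa)=-\cM_q(\kappa^2),\qquad y_q(t)=-\big\la\big(t^2H_q^{-1}-2H_q^{-2}(1-\cos t\sqrt{H_q})\big)b,\tilde b\big\ra.
\end{equation}
The second formula is used for $q\ge0$, in which case $H_q\ge c>0$.

For a large integer $K$, let $\cD_q(\Omega)$ be the restriction of $\cM_q$ to
\[
\mathcal Z_K:=\{\lambda:\ K^{2s}/5\le\re\lambda\le2K^{2s},\ K^{2s-1}\le\im\lambda\le K^{2s}\},
\]
regarded as an element of $\mathcal B_K:=C(\mathcal Z_K)$. With $C_0=5$ it has the following properties.
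\begin{itemize}
\item[(D1)] $\|\cD_q(\Omega)-\cD_{q'}(\Omega)\|_{\mathcal B_K}\le K^{C_0}\|q-q'\|_{L^\infty}$.
\item[(D2)] The map $X\mapsto\cD_q((\Id+X)\Omega)$ is $C^3$ on a fixed ball about $0$ in $C^1(\R^n;\R^n)$, and its first three derivatives are bounded by $K^{C_0}$.
\end{itemize}
Indeed, $(H_q-\lambda)^{-1}:H^{-s}(\Omega)\to\wt H^s(\Omega)$ has norm at most $CK$ on $\mathcal Z_K$. Here $\wt H^a(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $H^a(\R^n)$, and $H^a(\Omega)$ is the space of restrictions. After pulling back by $\Phi=\Id+X$, the kernel of $(-\Delta)^s$ becomes a multiple of $|\Phi(x)-\Phi(y)|^{-n-2s}\det\nabla\Phi(x)\det\nabla\Phi(y)$. Hence the bilinear form of $H_q-\lambda$, divided by $|\lambda|$ in its zeroth order part, and the two sources have bounded derivatives in $X\in C^1$. Both properties now follow from the resolvent identity, if $\wt H^s(\Omega)$ is given the norm $\|u\|_{H^s}+K^s\|u\|$, in which the form has bounded derivatives and its inverse has norm at most $CK$.

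\subsection{Semiclassical notation}\label{sec:notation}
In the rest of this section and in Sections \ref{sec:high} and \ref{sec:stab}, we use the parameters
\[
h^{-1}\in[K/2,K],\qquad\tau=\gamma\log K,\qquad\omega=K^{-\eta'},\qquad\im z=\tau,\quad|\re z|\le\omega^{-12},
\]
where $0<\eta'\ll\gamma\ll1$ and $K$ is large. We set
\[
L:=(-h^2\Delta)^s,\qquad A:=h^{2s}H_q,\qquad\zeta:=1+2shz,\qquad R:=(A-\zeta)^{-1}.
\]
Note that $\lambda=h^{-2s}\zeta\in\mathcal Z_K$. We write $a\lesssim a'$ for $a\le\omega^{-C}a'$, where the exponent depends only on $n,s$. In a bound $K^{-c}$, the exponent $c>0$ also depends only on $n,s$. We take $\gamma$ and $\eta'$ so small that such a bound absorbs the factors $e^{C\tau}$ and $\omega^{-C}$ that occur, and so that $K^{-c}\le e^{-\tau(\operatorname{diam}\Omega+1)}$. These choices do not depend on $M$.

For $s>1/2$ the potential is a weak perturbation, so we must keep track of differences. Put $\delta_K:=\min\{1,K^{1-2s}\}$. We say that a bound for a quantity $v_q$ holds \emph{for the pair} $q_1,q_2$ if it holds for $v_{q_1}$, for $v_{q_2}$ and for $\delta_K^{-1}(v_{q_1}-v_{q_2})$. This is no extra condition when $s\le1/2$. Bounds for the pair can be multiplied in multilinear expressions.

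Let $\|u\|_a:=\|\la hD\ra^au\|_{L^2(\R^n)}$, and let $\|\cdot\|_{a,\Omega}$ be the corresponding restriction norm. We fix
\[
\sigma:=\tfrac{1-s}2,\qquad\text{so that}\qquad\tfrac12-s<\sigma<\tfrac12,\quad s<1-\sigma<s+\tfrac12.
\]
We identify $H^{\pm\sigma}(\Omega)$ with $\wt H^{\pm\sigma}(\Omega)$ and define
\[
\|u\|_\pm:=h^{\pm\sigma}\|u\|_{H^{\pm\sigma}},\qquad\|u\|_*:=\|u\|_-+\|u\|_s.
\]

\subsection{Boundary traces}
Let $\Pi_1$ be the spectral projection of $H_q$ on $(-\infty,2^{2s})$, and for $k\ge2$ let $\Pi_k$ be the one on $[k^{2s},(k+1)^{2s})$. Put
\[
Nu:=\Gamma(1+s)h^s(u/d^s)|_{\p\Omega}.
\]
We use three known facts.

First, $(-\Delta)^s:\wt H^{s+t}(\Omega)\to H^{t-s}(\Omega)$ is an isomorphism for $0\le t<1/2$ \cite{BN}. By interpolation, iteration and duality, $(\sum k^{2a}\|\Pi_ku\|^2)^{1/2}$ is therefore equivalent to the norm of $\wt H^a(\Omega)$ for $0\le a<s+\frac12$, and to that of $H^a(\Omega)$ for $-s-\frac12<a\le0$. The semiclassical norms correspond to the weights $\la hk\ra^a$, and $\|\cdot\|_\pm$ to the weights $(hk)^{\pm\sigma}$.

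Second, if $u\in\wt H^s(\Omega)$ and $Lu\in L^\infty(\Omega)$, then $u\in C^s(\R^n)$ and $u/d^s\in C(\overline\Omega)$. If $(H_q-\lambda)u\in C^1(\overline\Omega)$, then also $|\nabla u|\le C_ud^{s-1}$ \cite{RoS}. The Green function estimates \cite{CS} give $|u|\le Cd^s\|(-\Delta)^su\|_{L^p(\Omega)}$ for $p>n/s$.

Third, we use the Pohozaev identity of \cite[Theorem 1.3]{DFW}. If $u,v\in\wt H^s(\Omega)$, the functions $Lu,Lv$ are bounded and locally Lipschitz in $\Omega$, and $X$ is a Lipschitz vector field, then
\begin{equation}\label{eq:poh}
\int_\Omega(Lu\,X\cdot\nabla v+Lv\,X\cdot\nabla u)\,dx=-\int_{\p\Omega}X_\nu\,Nu\,Nv\,dS-h^{2s}\mathsf E_X(u,v).
\end{equation}
Here $\mathsf E_X$ is the derivative at $t=0$ of the form of $(-\Delta)^s$ pulled back by $\Id+tX$. It is bounded on $H^s\times H^s$.

\begin{lem}\label{lem:trace}
The map $N$ extends continuously from finite sums of eigenfunctions to $RH^\sigma(\Omega)$. The extension is the pointwise trace of $RF$ when $F$ is also bounded. Moreover,
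\begin{gather}
\|NRF\|+\|RF\|_+\le Ch^{-1}\|F\|_+,\qquad\|RF\|_-\le Ch^{-1}\|F\|_{\sigma-1,\Omega},\label{eq:res}\\
\|u\|_*\le C\min\{\|u\|,\|u\|_-\}+Ch^{-\sigma}\|(A-\zeta)u\|_{-s,\Omega}.\label{eq:ell}
\end{gather}
The bounds \eqref{eq:res} hold for the pair.
\end{lem}

\begin{proof}
Let $u$ be real and in the range of $\Pi_k$. Then $(-\Delta)^su=(k^{2s}-q)u+u'$ in $\Omega$, where $u'$ lies in the same range and $\|u'\|\le Ck^{2s-1}\|u\|$. Apply \eqref{eq:poh} with $v=u$ and $X_\nu=1$. Integrate the first term by parts, and bound the second by $C\|u'\|_{H^{1/2}}\|u\|_{H^{1/2}}\le Ck^{2s}\|u\|^2$. This gives $\|Nu\|\le C(hk)^s\|u\|$. Therefore
\begin{equation}\label{eq:cluster}
\|NRF\|\le C\sum_k(hk)^sD_k^{-1}\|\Pi_kF\|,
\end{equation}
where $D_k$ is the distance from $\zeta$ to the spectrum of $A$ on the range of $\Pi_k$. With $k_*=h^{-1}(\re\zeta)^{1/2s}=h^{-1}+O(|z|)$, we have
\begin{equation}\label{eq:Dk}
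D_k\ge ch(1+|k-k_*|)\ \text{ if }\tfrac12\le hk\le2,\qquad D_k\ge c\la hk\ra^{2s}\ \text{ otherwise.}
\end{equation}
Hence $\sum(hk)^{2s-2\sigma}D_k^{-2}\le Ch^{-2}$, which proves the bound for $NR$. The other bounds follow from \eqref{eq:Dk} by comparing weights. For the pair, use $R_{q_1}-R_{q_2}=-h^{2s}R_{q_1}(q_1-q_2)R_{q_2}$. Finally, if $F$ is bounded, then $e^{-tH_q}F\to F$ in $H^\sigma$ and in every $L^p$, $p<\infty$, as $t\to0$. Both notions of trace pass to this limit, so they agree.
\end{proof}

We define the \emph{Poisson operator} $\cP:L^2(\p\Omega)\to H^{-\sigma}(\Omega)$ by
\[
\la\cP g,F\ra=h\int_{\p\Omega}g\,NRF\,dS.
\]
By \eqref{eq:res}, $\|\cP g\|_-\le C\|g\|$ for the pair.

For $\varrho\in C_c^\infty(\R^n)$, the pseudodifferential calculus gives
\begin{equation}\label{eq:comm}
h^{-1}[L,\varrho]u=-2is\,h^{2s-1}\la D\ra^{2s-2}D\cdot(u\nabla\varrho)+h^{2s-1}\mathsf R_\varrho u,
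\end{equation}
where $\mathsf R_\varrho$ has order $2s-2$ on bounded sets. The last term, paired with $v$, is at most $C_\varrho h^s\|u\|_-\|v\|_-$. Here and below $C_\varrho$ is bounded by a multiple of a fixed $C^j$ norm of $\varrho$. Since $[L,\varrho]$ has order $2s-1$, multiplication by $\varrho$ preserves $RH^\sigma(\Omega)$, and it commutes with $N$. Let $u=\cP g+RF$ with $F\in H^{\sigma-1}(\Omega)$, and suppose that $\varrho g=0$ and $\varrho F\in L^2$. By transposition, $(A-\zeta)(\varrho u)=[L,\varrho]u+\varrho F$. With \eqref{eq:ell} we obtain $\varrho u\in\wt H^s(\Omega)$ and
\begin{equation}\label{eq:loc}
\begin{split}
\|(A-\zeta)(\varrho u)\|_{-s,\Omega}&\le C_\varrho h^{1/2}\|u\|_-+\|\varrho F\|,\\
\|\varrho u\|_*&\le C_\varrho\|u\|_-+Ch^{-\sigma}\|\varrho F\|.
\end{split}
\end{equation}

\subsection{Variation of the domain}\label{sec:var}
Let $x_0,y_0\in\p\Omega$ with $\ell:=|x_0-y_0|\ge8t_0$. Fix $\eps>0$ such that $(10+2\operatorname{diam}\Omega)\eps\le t_0$ for all admissible $\Omega$. Let $\chi\in C_c^\infty(B_{3\eps}(y_0))$ be radial, nonincreasing, and equal to one on $B_{2\eps}(y_0)$. Let $\wt\chi\in C_c^\infty(B_{4\eps}(y_0)\setminus\overline{B_\eps(y_0)})$ equal one near $\supp\nabla\chi$. Put $\cF(u,v):=h^{-1}\la[L,\chi]u,v\ra$. By \eqref{eq:comm}, and because the kernel of $L$ is smooth off the diagonal,
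\begin{equation}\label{eq:flux}
\cF(u,v)=\cF(\wt\chi u,\wt\chi v)+O(h^s\|u\|_-\|v\|_-),\qquad|\cF(\wt\chi u,\wt\chi v)|\le C\|\wt\chi u\|_*\|\wt\chi v\|_*.
\end{equation}
For $g$ supported in $B_{\eps/4}(x_0)$ and $g'$ supported in $B_{\eps/4}(y_0)$, we may thus define
\[
\cN(g,g'):=\cF(\cP g,\cP g').
\]

\begin{lem}[Second variation]\label{lem:var}
Let $X$ and $Y$ be $C^2$ vector fields supported in $B_{\eps/4}(x_0)$ and $B_{\eps/4}(y_0)$. Put $w:=NRb$ and $\tilde w:=NR\tilde b$. The second derivative of $\cM_q(h^{-2s}\zeta)$ with respect to the domain satisfies
\[
h^{1-2s}D^2\cM_q(X,Y)=\cN(X_\nu w,Y_\nu\tilde w)+\cN(X_\nu\tilde w,Y_\nu w).
\]
\end{lem}

\begin{proof}
By bilinearity we may take $X,Y$ real. Let $u=Rb$ and $\tilde u=R\tilde b$. Differentiating the pulled-back problem shows that the derivative of $h^{-2s}\cM_q=\la Rb,\tilde b\ra$ in the direction $X$ is
\[
\int_\Omega\big(\tilde u\operatorname{div}(bX)+u\operatorname{div}(\tilde bX)-u\tilde u\operatorname{div}((h^{2s}q-\zeta)X)\big)dx-h^{2s}\mathsf E_X(u,\tilde u).
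\]
By \eqref{eq:poh} this equals $\int X_\nu w\tilde w\,dS$. This is Hadamard's formula, cf.\ \cite{DFW,DS}. It holds with any smooth function in place of $\tilde b$. Hence the solution $u_t$ in $(\Id+tX)\Omega$ has the distributional derivative $\dot u=h^{-1}\cP(X_\nu w)$ at $t=0$.

The deformation does not move $B_{4\eps}(y_0)$. Thus $\chi u_t=R(\chi b+[L,\chi]u_t)$, where $R$ is the resolvent in $\Omega$, and $\wt\chi u_t$ is differentiable in $H^s$. It follows that $[L,\chi]u_t$ is differentiable in $H^{1-s}(\Omega)\subset H^\sigma(\Omega)$. So the derivative of $Nu_t$ on $\supp Y$ is $NR[L,\chi]\dot u$, and likewise for $\tilde u$. It remains to differentiate Hadamard's formula for $Y$ and use the definition of $\cP$.
\end{proof}

\section{Random domains}\label{sec:random}

The reduction in this section uses only (D1) and (D2). It will be applied again in Section \ref{sec:spec}, where \eqref{eq:adm2} is dropped.

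\subsection{Separated pairs}
A \emph{grating} is a complex vector field $e^{iK\phi}\mathbf a$, supported in a ball of radius $o(1)$ centered on $\p\Omega$, such that $\phi$ is real and, on the support,
\[
\|\phi\|_{C^{r_1+1}}\le C,\qquad|\nabla\phi|\ge1/C,\qquad|\nabla^j\mathbf a|\le K^{1+2j/3}\quad(0\le j\le r_1).
\]
Let $\cH$ be the Hessian at $X=0$ of $(\cD_{q_1}-\cD_{q_2})((\Id+X)\Omega)$, extended to be complex bilinear.

\begin{defi}
The pair $q_1,q_2$ is \emph{$J$-separated} in $\Omega$ at frequency $K$ if there are gratings $X_j,Y_j$ and linear functionals $\cL_j$ on $\mathcal B_K$ of norm at most $K^{C_1}$, $1\le j\le J$, such that
\begin{equation}\label{eq:sep}
|\cL_j\cH(X_{j'},Y_{j''})-\delta_{jj'}\delta_{jj''}|\le J^{-10}\quad\text{for all }j,j',j''.
\end{equation}
\end{defi}

The exponents $C_0,C_1$ depend only on $n$. We choose $r_1$ large in terms of them, and then $r_0$ larger still.

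\begin{lem}[Small-ball estimate]\label{lem:ball}
Let $G$ be a centered Gaussian vector in a separable real Banach space. Let $P$ be a continuous $\mathbb C^J$-valued polynomial of degree at most two, with Hessian $B$. Suppose that $X_j,Y_j$ have norm at most $1/J$ in the complexified Cameron--Martin space, and that
\[
|B_j(X_{j'},Y_{j''})-\Lambda\delta_{jj'}\delta_{jj''}|\le2\Lambda J^{-10}
\]
for some $\Lambda>0$. Then $\mathbb P(|P(G)|_\infty\le\Lambda J^{-10})\le e^{-cJ}$ for large $J$, with an absolute $c>0$.
\end{lem}

\begin{proof}
Let $U,V$ be independent, with independent copies $U',V'$. Two applications of the Cauchy--Schwarz inequality give the decoupling inequality of \cite{CTV}: for any event $E(U,V)$,
\[
\mathbb P(E(U,V))^4\le\mathbb P\big(E(U,V)\cap E(U',V)\cap E(U,V')\cap E(U',V')\big).
\]
Put $\delta=\Lambda J^{-10}$, and let $\mathsf p$ be the probability to be estimated. Let $G_1,G_2,\dots$ be independent copies of $G$. Write $G=(G_1+G_2)/\sqrt2$ in law, decouple, and take the alternating sum of the four values of $P$. This gives $\mathsf p^4\le\mathbb P(|B(G_1,G_2)|_\infty\le4\delta)$. Decoupling again gives
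\[
\mathsf p^{16}\le\mathbb P(|B(Z,Z')|_\infty\le16\delta),\qquad Z=G_1+iG_3,\quad Z'=G_2+iG_4.
\]
Let $a_j,a'_j$ be independent complex variables whose real and imaginary parts are independent standard Gaussians. The covariance of $\sum a_jX_j$ is dominated by that of $Z$. So in law $Z=Z_0+\sum a_jX_j$ and $Z'=Z'_0+\sum a'_jY_j$, with all summands independent. Condition on $Z_0,Z_0'$, decouple once more, and use Jensen's inequality to obtain
\[
\mathsf p^{64}\le\mathbb P\Big(\Big|B\Big(\sum a_jX_j,\sum a'_jY_j\Big)\Big|_\infty\le32\delta\Big).
\]
On the last event, either some $|a_j|$ or $|a_j'|$ exceeds $J$, or $|a_ja'_j|\le32J^{-10}+2J^{-6}$ for all $j$. Its probability is therefore at most $2Je^{-J^2/2}+2^{-J}$ for large $J$.
\end{proof}

\begin{prop}\label{prop:random}
Let $r\ge r_0$, $\eta>0$, $\delta(K)\ge1/K$ and $m>\max\{r,3\beta n/\eta\}$. Suppose that, for all large $K$ and in every $2M_0$-admissible domain $\Omega'$, each pair in $\cQ(Q,m,M)$ with $\|q_1-q_2\|_{L^\infty(\Omega')}\ge\delta(K)$ is $J$-separated for some $J\in[K^\eta,K]$. Then, almost surely on the event that $\Omega=(\Id+\Xi)\Omega_0$ is $M_0$-admissible, there is $K_0$ such that
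\begin{equation}\label{eq:key}
\|q_1-q_2\|_{L^\infty(\Omega)}\ge2\delta(K)\quad\Longrightarrow\quad\|\cD_{q_1}(\Omega)-\cD_{q_2}(\Omega)\|_{\mathcal B_K}\ge K^{-3\beta}
\end{equation}
for all $K\ge K_0$ and all $q_1,q_2\in\cQ(Q,m,M)$.
\end{prop}

\begin{proof}
Write $\Xi=\Xi'+\Xi''$, where $\Xi''$ contains the modes $|k|\ge K^{0.9}$. Put $\Phi=\Id+\Xi'$ and $\Omega'=\Phi(\Omega_0)$. Almost surely on the given event, for all large $K$,
\begin{equation}\label{eq:event}
\Omega'\text{ is $2M_0$-admissible}\quad\text{and}\quad\|\Xi''\|_{C^1}\le K^{-0.9\beta+n+3}.
\end{equation}
In this proof, exponents denoted by $C$ do not depend on $\beta$.

\step{Step 1. One pair.}
Condition on $\Xi'$, with $\Omega'$ admissible, and fix a pair with $\|q_1-q_2\|_{L^\infty(\Omega')}\ge\delta(K)$. Let $P$ be the second order Taylor polynomial at zero of
\[
\Xi''\mapsto\big(\cL_j(\cD_{q_1}-\cD_{q_2})((\Id+\Xi''\circ\Phi^{-1})\Omega')\big)_{j\le J}.
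\]
If \eqref{eq:event} holds and
\begin{equation}\label{eq:bad}
\|\cD_{q_1}(\Omega)-\cD_{q_2}(\Omega)\|_{\mathcal B_K}\le K^{-2.5\beta},
\end{equation}
then (D2) gives $|P(\Xi'')|_\infty\le K^{C-2.5\beta}$, since the Taylor remainder is at most $K^{C-2.7\beta}$.

Extend $X_j\circ\Phi$ and $Y_j\circ\Phi$ periodically. This does not change them near $\overline{\Omega_0}$. Discard their Fourier modes outside $K^{0.9}\le|k|\le K^{1.1}$. Each integration by parts gains $K^{-1/3}$ in the low modes and $K/|k|$ in the high modes. Hence, for $r_1$ large, the fields change by at most $K^{-C_0-C_1-20}$ in $C^1$, and \eqref{eq:sep} persists with $2J^{-10}$. The truncated fields have Cameron--Martin norm at most $CK^{1.1\beta+1}$ for $\Xi''$. After multiplication by $K^{-1.1\beta-3}$, they satisfy the hypotheses of Lemma \ref{lem:ball} with $\Lambda=K^{-2.2\beta-6}$. For $r_0$ large we have $K^{C-2.5\beta}\le\Lambda J^{-10}$. Thus \eqref{eq:event} and \eqref{eq:bad} hold together with conditional probability at most $e^{-cK^\eta}$.

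\step{Step 2. All pairs.}
The set $\cQ(Q,m,M)$ has a $K^{-3\beta}$-net in $L^\infty$ with at most $\exp(CK^{3\beta n/m})$ elements \cite{KT}, and $3\beta n/m<\eta$. By Step 1 and the Borel--Cantelli lemma, almost surely on the given event and for all large $K$, \eqref{eq:bad} fails for every pair in the net with $\|q_1-q_2\|_{L^\infty(\Omega')}\ge\delta(K)$. Now approximate a pair as in \eqref{eq:key} by a pair in the net. By \eqref{eq:event} the approximating pair satisfies this lower bound. By (D1), the data of the original pair differ by at least $K^{-2.5\beta}-2K^{C_0-3\beta}\ge K^{-3\beta}$.
\end{proof}

\subsection{Choice of chords}
A \emph{chord} is a segment $[x_0,y_0]$ with endpoints on $\p\Omega$ and interior in $\Omega$. We denote its length by $\ell$, its direction by $\theta$, and the integral of $q_1-q_2$ over it by $I$.

\begin{lem}\label{lem:chord}
Suppose that $\|q_1-q_2\|_{L^\infty(\Omega)}\ge\omega_0$, with $\omega_0$ small. Put $\omega=\omega_0^{C_2}$, where $C_2=C_2(n)\ge2$ is large. There is a chord such that
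\begin{itemize}
\item[(i)] $\omega\le|\theta\cdot\nu|\le1-\omega$ at both ends;
\item[(ii)] $d(x)\ge\omega\min\{|x-x_0|,|x-y_0|\}$ on the chord;
\item[(iii)] $|I|\ge\omega$, and $\dist(I,2\pi\Z)\ge\omega$ if \eqref{eq:adm2} holds.
\end{itemize}
If $J\rho\le\omega^8$, there are also chords $[x_0,y_j]$, $1\le j\le J$, with $|y_j-y_0|\le J\rho$, that satisfy {\rm(i)--(iii)} with $c\omega$ in place of $\omega$, and such that
\begin{equation}\label{eq:fan}
|\ell_j-\ell_{j'}|\ge c\omega\rho,\qquad|\theta_j-\theta_{j'}|\ge c\omega\rho\qquad(j\ne j').
\end{equation}
\end{lem}

\begin{proof}
Testing against a bump of radius $c\omega_0$ gives $\|1_\Omega(q_1-q_2)\|_{H^{-1/2}}\ge\omega_0^C$. By the Fourier slice theorem, the X-ray transform of $1_\Omega(q_1-q_2)$ has $L^2$ norm at least $\omega_0^C$. It is bounded, so its modulus is at least $\omega_1=\omega_0^C$ on a set of lines of measure at least $\omega_1$. Under \eqref{eq:adm2} the transform is Lipschitz and vanishes on distant lines. By the intermediate value theorem we may then assume that its modulus is also at most $1$ on this set.

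Discard the lines that contain a point where $|d|\le\omega_2^2$ and $|\theta\cdot\nabla d|\notin[\omega_2,1-\omega_2]$. These lie within $C\omega_2^{1/2}$ of the tangent or the normal lines of $\p\Omega$. Those form Lipschitz families of dimension $2n-3$ and $n-1$ in the $(2n-2)$-dimensional space of lines. The discarded measure is thus at most $C\omega_2^{1/2}$, and a line remains if $\omega_2=\omega_1^3$. It contains at most $C\omega_2^{-2}$ chords, all of which satisfy (i) and (ii). Their integrals add up to the X-ray transform, so one of them satisfies (iii).

For the last assertion, take $y_j$ at distance $j\rho$ along the boundary geodesic that leaves $y_0$ in the direction of the tangential part of $\theta$. By (i), the length and the direction of the chord both change at a rate at least $c\omega$.
\end{proof}

\section{High-frequency solutions}\label{sec:high}

We need three facts about the terms in Lemma \ref{lem:var}: the leading term of $w$, the leading term of $\cP g$ for oscillating $g$, and an upper bound for $\cN$. In this section $S:=K^{\eps_0}$, where $\eps_0=\eps_0(n,s)>0$ is so small that the fixed powers of $S$ below are absorbed by the accompanying powers of $h$. \emph{Negligible} means $O(K^{-3})$ in $C^1$. Here and in Section \ref{sec:stab}, the symbol $O(\cdot)$ allows factors $\omega^{-C}$.

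\subsection{Geometrical optics and boundary layers}
If $\phi$ is real and $\nabla\phi\ne0$ on the compact support of $a$, stationary phase gives, for $\Lambda\ge1$,
\begin{equation}\label{eq:wkb}
(-\Delta)^s(e^{i\Lambda\phi}a)=\Lambda^{2s}e^{i\Lambda\phi}\big(|\nabla\phi|^{2s}a+\Lambda^{-1}\mathsf T_\phi a\big)+O(\Lambda^{2s-2}),
\end{equation}
see \cite[Section 2]{CdHS}. Here
\[
\mathsf T_\phi a:=-i\big(\mathbf v\cdot\nabla a+\tfrac12a\operatorname{div}\mathbf v\big),\qquad\mathbf v:=2s|\nabla\phi|^{2s-2}\nabla\phi.
\]
Differentiating the remainder costs a factor $\Lambda$. Its constant is linear in a fixed $C^j$ norm of $a$, and polynomial in the bounds for $\phi$ and $1/|\nabla\phi|$.

Let $\Theta$ be a smooth function with $\Theta=0$ on $(-\infty,1]$ and $\Theta=1$ on $[2,\infty)$. Write $L=L^\sharp+L^\flat$, where the kernel of $L^\flat$ is that of $L$ multiplied by $\Theta(2|x-x'|/hS)$. Then $L^\sharp$ has range $hS$. Suppose that a function oscillates in some direction at a frequency at least $c\omega/h$, and that its amplitude varies in this direction on a scale at least $hS$. Then $L^\flat$ applied to it is negligible, because each integration by parts gains $\omega^{-C}S^{-1}$. We refer to this as \emph{locality}.

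We next solve the model problem on the half-line by Wiener--Hopf factorization. The functions $F_p$ below are, up to normalization, those of Kwa\'snicki \cite{Kw}. The function $\vartheta(v):=\pi^{-1}\arg(1-v^se^{-i\pi s})$ increases from $0$ to $1-s$ on $(0,\infty)$, and it approaches both limits at a power rate. Comparing arguments on the negative axis and the behavior at infinity gives
\[
\frac{t^s-1}{t-1}=\exp\Big(-\int_0^\infty\log(v+t)\,d\vartheta(v)\Big).
\]
For $0\le p<1$, put $\mu:=\sqrt{1-p^2}$, $L_p:=(p^2+D_t^2)^s$ and
\[
E_p(\xi):=\exp\Big(-\int_0^\infty\log\big(\sqrt{v+p^2}+i\xi\big)\,d\vartheta(v)\Big).
\]
This function is holomorphic and has no zeros in $\im\xi<p$. It satisfies $E_p(\xi)\sim(i\xi)^{s-1}$ at infinity, $E_0(\xi)=1+O(|\xi|^s)$ at zero, and
\begin{equation}\label{eq:WH}
(p^2+\xi^2)^s-1=(\xi^2-\mu^2)E_p(\xi)E_p(-\xi).
\end{equation}
For $p\ge c\omega$ it obeys symbol estimates in $\im\xi\le p/2$, as do its $p$-derivatives, with constants $\lesssim1$. Define $U$ and, for $p,\mu\ge c\omega$, $F_p$ as the functions supported in $t\ge0$ with Fourier--Laplace transforms
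\[
\hat U(\xi)=\frac1{i\xi(\xi-1)E_0(\xi)},\qquad\hat F_p(\xi)=\frac1{(\mu^2-\xi^2)E_p(\xi)},\qquad\im\xi<0.
\]
Since $E_p(-\xi)$ is holomorphic in the upper half-plane, \eqref{eq:WH} shows that
\[
(L_0-1)U=1,\qquad(L_p-1)F_p=0\qquad\text{for }t>0.
\]
As $t\to0^+$, we have $U\sim it^s/\Gamma(1+s)$, $F_p\sim t^s/\Gamma(1+s)$ and $F_p'=O(t^{s-1})$. Shifting the contour gives, together with derivatives,
\begin{equation}\label{eq:Ffar}
F_p'+i\mu F_p=e^{i\mu t}/E_p(\mu)+O(e^{-pt/2})\qquad(t\ge1).
\end{equation}

In the collar we use the coordinates $(y,d)$, $y\in\p\Omega$. Given a boundary phase $\phi_0$ and a profile $G(y,t)$, we write $[G]:=e^{i\phi_0(y)/h}G(y,d/h)$ and $p:=|\nabla_{\p\Omega}\phi_0|$.

\begin{lem}\label{lem:freeze}
Suppose that either $\phi_0=0$, or $c\omega\le p\le1$ on the support of $G$. Let $G$ be supported in $0\le t\le20S$, and let its Fourier transform in $t$ satisfy $|\nabla_y^j\hat G|\lesssim S^{C_j}\la\xi\ra^{-1-s}$. Then $\|[G]\|_{\max\{s,\sigma\}}\lesssim S^Ch^{1/2}$. In the layer $0<d<9hS$, the difference $L[G]-[L_pG]$ is bounded, and it is $O(h^{5/4})$ in the semiclassical $H^\sigma$ norm.
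\end{lem}

\begin{proof}
The first bound is Plancherel's theorem. For the second, write $[G]$ as a superposition of the waves $e^{i(\phi_0+\xi d)/h}\hat G(y,\xi)$, cut off to the collar. The squared gradient of the phase is $p^2+\xi^2+O(|d|)$, with no error if $\phi_0=0$. By \eqref{eq:wkb}, in the layer $L$ multiplies such a wave by $(p^2+\xi^2)^s$, up to an error
\[
O\big(S^Ch\la\xi\ra^{2s-1}\la\xi\ra^{-1-s}\big).
\]
Applying $h\nabla$ costs a factor $\la\xi\ra$. If $\phi_0=0$ and $|\xi|\le1$, the factor $h$ is replaced by $h^{2s}\la\xi/h\ra^{2s-1}$, whose integral is still $O(h)$. The layer has volume $O(hS)$, and $\int\la\xi\ra^{s-2+\sigma}d\xi<\infty$. Interpolation and Minkowski's inequality give the bound $O(S^Ch^{3/2})$.
\end{proof}

\subsection{The boundary values produced by the source}

\begin{lem}\label{lem:illum}
For $h^{-1}$ in a subset of $[K/2,K]$ of relative measure at least $9/10$, and for all $z$ as in Section~{\rm\ref{sec:notation}},
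\[
\|w-ib\|+\|\tilde w-i\tilde b\|\lesssim e^{-\tau t_0}\quad\text{for the pair.}
\]
\end{lem}

\begin{proof}
It suffices to treat $w$.

\step{Step 1. An approximate solution.}
Let $\chi_0(d)$ equal one for $|d|\le t_0$ and be supported in $|d|<2t_0$. Let $a$ be $\chi_0$ times the solution of $\mathsf T_da^\circ=2sza^\circ$ with $a^\circ=b$ on $\p\Omega$. Then $a$ and its derivatives are $O(e^{-\tau d})$. Split $U=U_0+U_1$, where $U_1(t):=\Theta(t/S)e^{it}/E_0(1)$, and put
\[
u:=\chi_0b\,U_0(d/h)-(1-\chi_0)b1_\Omega+aU_1(d/h).
\]
Then $u\in\wt H^s(\Omega)$ and $Nu=ib$.

For the last term of $u$ we claim that
\[
(L-\zeta)(aU_1(d/h))=\chi_0b\,((L_0-1)U_1)(d/h)+O(he^{-\tau t_0})\quad\text{in }\|\cdot\|_+.
\]
In $d<9hS$ this follows from locality and Lemma \ref{lem:freeze}, since $a$ differs from $b$ by $O(hS)$ in the layer. In $d>3hS$, locality lets us remove the factor $\Theta$. Then $(L_0-1)U_1$ is negligible, and \eqref{eq:wkb} leaves only an $O(h^2e^{C\tau})$ remainder and the derivative of $\chi_0$, which is supported in $d\ge t_0$.

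On $\supp\chi_0$ we have $U_0(d/h)=\Sigma_h(d)$, where $\Sigma_h(d):=U_0(d/h)+\Theta(d/2t_0)$. In $\hat\Sigma_h$, the pole of $\hat U$ at $1$ has been removed by $U_1$, and the pole at $0$ by the last term. Hence, uniformly in $h$,
\[
|\hat\Sigma_h(\xi)|\le C|\xi|^{s-1}\ \ (|\xi|\le1),\qquad|\hat\Sigma_h(\xi)|\le CS|\xi|^{-1}\la\xi/K\ra^{-s}\ \ (|\xi|\ge1).
\]
By \eqref{eq:wkb}, the functions $f_\xi:=((-\Delta)^s-|\xi|^{2s})(e^{i\xi d}\chi_0b)$ satisfy $\|f_\xi\|_{H^\sigma(\Omega)}\le C\la\xi\ra^{2s-1+\sigma}$. Also, the first two terms of $u$ have $H^\sigma$ norm at most $CS$. So their product with $1-\zeta$ is $O(Sh^{1+\sigma})$ in $\|\cdot\|_+$. Using $(L_0-1)U=1$, we obtain
\[
(A-\zeta)u=b+\cR_1+\cR_2,\qquad\cR_2=h^{2s}\Big(f_*-qb+\frac1{2\pi}\int\hat\Sigma_h(\xi)f_\xi\,d\xi\Big).
\]
Here $f_*\in C^1(\overline\Omega)$ does not depend on $h$, $z$ or $q$. The term $\cR_1$ does not depend on $q$, and $\|\cR_1\|_+\lesssim he^{-\tau t_0}$. Both residuals are bounded functions. Thus $w=ib-NR\cR_1-NR\cR_2$, and \eqref{eq:res} gives the required bound for $NR\cR_1$.

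\step{Step 2. Averaging in the frequency.}
Let $\operatorname{Av}$ be the mean over $h^{-1}\in[K/2,K]$. By \eqref{eq:Dk}, $\operatorname{Av}\sup_zD_k^{-1}\lesssim\la k/K\ra^{-2s}$. For a fixed $F$, \eqref{eq:cluster} therefore gives
\[
\operatorname{Av}\sup_z\|NRF\|\lesssim\sum_k\la k/K\ra^{-s}\|\Pi_kF\|\le CK^{s/2}\|F\|_{H^\sigma}.
\]
If $s>1/2$, then $\sigma<s$ and the same bound holds for $\|RF\|_+$. By the resolvent identity and \eqref{eq:res}, the displayed bound thus holds for the pair. Applying it to $f_*$ and to each $f_\xi$, we find that these terms contribute at most $O(S(K^{-3s/2}+K^{-1/2}))$ to $\operatorname{Av}\sup_z\|NR\cR_2\|$, for the pair. The term $qb$ contributes $O(K^{-3s/2})\le\delta_KK^{-c}$ for each potential. Markov's inequality completes the proof.
\end{proof}

\subsection{Beams emitted by a grating}
A \emph{beam} is a function $V=e^{i\phi/h}a$ such that $a$ has compact support and derivatives $O(1)$, and $\phi$ has bounded derivatives, with $|\nabla\phi|\ge1/2$. We also require that $|\nabla\phi|=1$ and $c\omega\le\p_d\phi\le1-c\omega$ on $\supp a\cap\{|d|\le20hS\}$. On the boundary we take $\phi_0=\phi$, so that $\mu=\p_d\phi$.

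\begin{lem}\label{lem:beam}
Let $V$ be a beam and $g:=E_p(\mu)V|_{\p\Omega}$. Then $\cP g=B-R\cR$, where $B=V$ in $\{d\ge2hS\}$ and
\[
\cR=\Theta(d/3hS)(L+h^{2s}q-\zeta)V+\cR_0+O_{L^2}(K^{-3}),\qquad\|\cR_0\|_{\sigma-1,\Omega}\lesssim h^{5/4}.
\]
In $\Omega$, both $B-V$ and $\cR_0$ are supported within distance $O(hS)$ of $\supp a\cap\p\Omega$, and they depend only on $V$ in that neighborhood.
\end{lem}

\begin{proof}
Let $Z:=h\p_d$, cut off outside the collar, and put
\[
v:=\big[E_p(\mu)\,a|_{\p\Omega}\,(1-\Theta(t/10S))F_p(t)\big],\qquad B_0:=Zv+i\mu v,
\]
\[
B:=B_0+\Theta(d/hS)(V-B_0).
\]
Then $Nv=g$, and $B\in H^{-\sigma}$. Lemma \ref{lem:freeze} applies to $v$ and to $\mu v$. The kernel of $L_p$ decays like $e^{-p|t|}$, so $(L-\zeta)v$ and $(L-\zeta)(\mu v)$ are $O(h^{5/4})$ in the semiclassical $H^\sigma$ norm on $0<d<9hS$.

Let $\varphi$ be a finite sum of eigenfunctions, or an element of $C_c^\infty(\Omega)$. Since $q=0$ on $\supp v$, the identity \eqref{eq:poh} with $X=\nabla d$ gives
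\begin{equation}\label{eq:green}
\la Zv,(A-\zeta)\varphi\ra=h\int_{\p\Omega}g\,N\varphi\,dS-\int_\Omega(L-\zeta)v\,Z\varphi\,dx+O(h\|v\|_s\|\varphi\|_s).
\end{equation}
The last two terms extend continuously to $\varphi\in\wt H^{1-\sigma}(\Omega)$, in which $C_c^\infty(\Omega)$ is dense. Also $B-Zv\in\wt H^s(\Omega)$. It follows that $B=\cP g+R\cR$, where $\cR\in H^{\sigma-1}(\Omega)$ is the distribution $(L+h^{2s}q-\zeta)B$ in $\Omega$.

By \eqref{eq:green}, $(L-\zeta)B_0$ is $O(h^{5/4})$ in the semiclassical $H^{\sigma-1}$ norm on $0<d<8hS$. We have $\phi=\phi_0+\mu d+O(d^2)$. So \eqref{eq:Ffar} shows that $V-B_0=O(hS^C)$ on $hS\le d\le10hS$, together with its semiclassical derivatives. By locality, $\cR_0:=(1-\Theta(d/3hS))(L^\sharp-\zeta)B$ has the stated properties. In $d\ge3hS$ we have $L^\sharp B=L^\sharp V$, and $L^\flat B$ and $L^\flat V$ are negligible.
\end{proof}

\subsection{An approximate speed of propagation}
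The next lemma is an estimate of Combes--Thomas type \cite{CT}. It is essential that the coefficient of $\ell$ in the exponent is one.

\begin{lem}\label{lem:speed}
In the setting of Section~{\rm\ref{sec:var}},
\[
|\cN(g,g')|\lesssim e^{-\tau(\ell-t_0/2)}\|g\|\|g'\|\quad\text{for the pair.}
\]
\end{lem}

\begin{proof}
Let $\theta=(y_0-x_0)/\ell$ and $\psi(x):=(1-\eps)\theta\cdot(x-x_0)$. Let $\chi_1\in C_c^\infty$ vanish on $B_{\eps/2}(x_0)$ and equal one near $\overline\Omega\setminus B_\eps(x_0)$. Put $\varrho:=\chi_1e^{\tau\psi}$. Consider $u=\cP g+hRF$ with $\|g\|+\|F\|\le1$, and let $v:=\varrho u$. Then $\|u\|_-\le C$. By \eqref{eq:loc} and \eqref{eq:ell}, $\|v\|_*\le e^{C\tau}$ and
\begin{equation}\label{eq:v}
\|v\|_*\le C\|v\|+K^{-c},\qquad\|(L-1)v\|_{-s,\Omega}\le K^{-c}.
\end{equation}
For each $\delta>0$ there is $C_\delta$ such that
\[
t^{2s-1}\le1+\delta t^{-2\sigma}+C_\delta(t^{2s}-1)^2\la t\ra^{-2s}\qquad(t>0).
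\]
Apply this with $t=h\la\xi\ra$. The second term is controlled by \eqref{eq:v}, and the third by \eqref{eq:v} and Lemma \ref{lem:app}. Choosing first $\delta$ and then the parameter in Lemma \ref{lem:app} small, we get
\begin{equation}\label{eq:sharp}
\|(h\la D\ra)^{s-1/2}v\|_{L^2(\R^n)}^2\le(1+\eps)\|v\|^2+K^{-c}.
\end{equation}

Now pair $(A-\zeta)v=[L,\varrho]u+h\varrho F$ with $\bar v$ and take imaginary parts. We have $u\nabla\varrho=(1-\eps)\tau\theta v+v_1$, where $v_1:=e^{\tau\psi}u\nabla\chi_1$ satisfies $\|v_1\|_*\lesssim e^{\eps\tau}$ by \eqref{eq:loc}. So \eqref{eq:comm} and \eqref{eq:sharp} give
\[
2s\tau\|v\|^2\le2s\tau(1-\eps^2)\|v\|^2+C\|v_1\|_*\|v\|_*+\|\varrho F\|\|v\|+K^{-c}.
\]
With \eqref{eq:v}, this yields $\|\varrho u\|_*\lesssim e^{\eps\tau}+\|\varrho F\|$.

Taking $F=0$ gives $\|\varrho\cP g\|_*\lesssim e^{\eps\tau}\|g\|$. This holds for the pair, by the same estimate applied to
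\[
h^{1-2s}(\cP_{q_1}-\cP_{q_2})g=-hR_{q_1}(q_1-q_2)\cP_{q_2}g.
\]
On $\supp\wt\chi$ we have $\psi\ge(1-\eps)(\ell-4\eps)$. By the choice of $\eps$, it follows that $\|\wt\chi\cP g\|_*\lesssim e^{-\tau(\ell-t_0/2)}\|g\|$ for the pair. By \eqref{eq:loc}, $\|\wt\chi\cP g'\|_*\le C\|g'\|$ for the pair. The lemma follows from \eqref{eq:flux}.
\end{proof}

\section{Stability for the fractional wave equation}\label{sec:stab}

\subsection{Distinct potentials are separated}

\begin{prop}\label{prop:sep}
There is $\eta>0$, independent of $M$, such that the following holds for large $K$ in every admissible domain. Each pair in $\cQ(Q,r,M)$ with $\|q_1-q_2\|_{L^\infty}\ge K^{-\eta}$ is $J$-separated at frequency $K$ for some $J\in[K^\eta,K]$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:chord} with $\omega_0=K^{-\eta}$, so that $\eta'=C_2\eta$. Take $\rho=\omega^{10}$ and $J_0=\lceil1/\omega\rceil$ chords. The chord $[x_0,y_0]$ meets $Q$, so $\ell\ge8t_0$ and Section \ref{sec:var} applies.

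\step{Step 1. The gratings.}
Let $\psi_j\ge0$ be a bump function of the distance to the line through $x_0$ and $y_j$, supported in the tube of radius $\omega^{15}$. We use only the part of this tube around $[x_0,y_j]$. For $x$ in it, let $[x^-,x^+]$ be the chord through $x$ with direction $\theta_j$. Its length $\ell_j(x)$ differs from $\ell_j$ by at most $C\omega^{14}$.

Let $\phi_{j,q}$ be the solution of
\[
|\nabla\phi|^{2s}+h^{2s}q=1
\]
near the chord that equals $\theta_j\cdot x$ near $x_0$. By the method of characteristics it exists for small $h$, and it has uniformly bounded derivatives in $x$ and in the parameter $h^{2s}$. On the part of the tube in $B_{6\eps}(y_0)$, where both potentials vanish,
\begin{equation}\label{eq:Psi}
\Psi_j:=\frac{\phi_{j,q_2}-\phi_{j,q_1}}h=h^{2s-1}\mathcal I_j(x,h^{2s}),\qquad\Big|\mathcal I_j(x,0)-\frac{I_j}{2s}\Big|\le C\omega^{14}.
\end{equation}
Here $\mathcal I_j$ is bounded in $C^2$, and $I_j$ is the integral of $q_1-q_2$ over $[x_0,y_j]$. On $\p\Omega$, put
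\[
g_j:=E_p(\mu)\psi_je^{i\theta_j\cdot x/h}\ \text{ near }x_0,\qquad g'_j:=E_p(\mu)\psi_je^{-i\phi_{j,q_1}/h}\ \text{ near }y_j,
\]
where $p,\mu$ are computed from the respective phases. Multiply by $\nu$ and extend off the boundary, keeping these phases. For $\eta$ small we obtain gratings $X_j,Y_j$ with normal components $g_j,g'_j$.

\step{Step 2. The Hessian.}
Let $h$ be as in Lemma \ref{lem:illum}. By Lemmas \ref{lem:var}, \ref{lem:illum} and \ref{lem:speed}, we have for the pair
\begin{equation}\label{eq:H1}
h^{1-2s}D^2\cM_q(X_{j'},Y_{j''})=-\cN(bg_{j'},\tilde bg'_{j''})-\cN(\tilde bg_{j'},bg'_{j''})+O(e^{-\tau(\ell+t_0/2)}).
\end{equation}
We compute the first term; the second is obtained by exchanging $b$ and $\tilde b$.

Let $V$ have the phase $\phi_{j',q}$ and the amplitude that solves $\mathsf T_\phi a=2sza$, with $a=b\psi_{j'}$ on the boundary near $x_0$. Cut it off just outside $\Omega$ near $x_0$, and at distances between $\eps/4$ and $\eps/2$ from $y_0$. Where the cutoffs equal one, its amplitude in $\Omega$ is $b(x^-)\psi_{j'}e^{iz|x-x^-|}+O(h^{2s})$. Define $V'$ in the same way from the phase $-\phi_{j'',q_1}$ and the boundary values $\tilde b\psi_{j''}$ near $y_{j''}$. Cut it off at distances between $5\eps$ and $6\eps$ from $y_0$, so that it serves for both potentials. By Lemma \ref{lem:chord}(i) and (ii), $V$ and $V'$ are beams. Let $B,B'$ be given by Lemma \ref{lem:beam}.

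By \eqref{eq:wkb}, the residuals of $V$ and $V'$ in $\Omega$ are $O(h^2)$ except for the terms containing a derivative of the interior cutoff. These terms are $O(he^{-\tau(\ell-\eps/2)})$ and $O(he^{-5\eps\tau})$, respectively. The bounds hold for the pair, because $\phi_{j',q_1}-\phi_{j',q_2}=O(h^{2s})$ and $h+h^{2s}\le\delta_KK^{-c}$. Put $u:=\cP(bg_{j'})-B$ and $u':=\cP(\tilde bg'_{j''})-B'$. Lemma \ref{lem:beam}, \eqref{eq:res} and \eqref{eq:loc} give, for the pair,
\begin{align*}
\|u\|_-+\|\wt\chi u\|_*&\lesssim e^{-\tau(\ell-\eps/2)},&\|\wt\chi B\|_*&\lesssim e^{-\tau(\ell-4\eps)},\\
\|u'\|_-+\|\wt\chi u'\|_*&\lesssim e^{-5\eps\tau},&\|\wt\chi B'\|_*&\lesssim e^{-\eps\tau}.
\end{align*}
By \eqref{eq:flux}, we can replace $\cN(bg_{j'},\tilde bg'_{j''})$ by $\cF(\wt\chi V,\wt\chi V')$, with an error $O(e^{-\tau(\ell+\eps/2)})$ for the pair. By \eqref{eq:wkb}, and with the same error, this equals
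\[
-2is\int VV'\,\theta_{j'}\cdot\nabla\chi\,dx.
\]
If $j'\ne j''$, the phase has gradient at least $c\omega^{11}$ by \eqref{eq:fan}, and the integral is negligible. Subtracting \eqref{eq:H1} for the two potentials, we arrive at
\begin{equation}\label{eq:H2}
h^{1-2s}\cH(X_{j'},Y_{j''})=2is\,\delta_{j'j''}\int(1-e^{i\Psi_{j'}})e^{iz\ell_{j'}(x)}\,d\mathsf m_{j'}(x)+O(\delta_Ke^{-\tau(\ell+\eps/2)})
\end{equation}
at $\lambda=h^{-2s}\zeta$. Here
\[
d\mathsf m_j:=\big(b(x^-)\tilde b(x^+)+\tilde b(x^-)b(x^+)\big)\psi_j^2\,\theta_j\cdot\nabla\chi\,dx
\]
is a positive measure, independent of $h$, with mass between $\omega^C$ and $C$.

\step{Step 3. Separation of the lengths.}
Choose an even $\varphi\in C_c^\infty(-1,1)$ with $\hat\varphi\ge0$ and $\hat\varphi(0)=1$. For $F\in\mathcal B_K$, put
\[
\cL_j^\circ F:=h^{1-2s}\int F\big(h^{-2s}(1+2sh(t+i\tau))\big)e^{-it\ell_j}\varphi(\omega^{12}t)\,\omega^{12}dt.
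\]
Applied to \eqref{eq:H2}, this replaces $e^{iz\ell_{j'}(x)}$ by $e^{-\tau\ell_{j'}(x)}\hat\varphi(\omega^{-12}(\ell_j-\ell_{j'}(x)))$. The first factor is comparable to $e^{-\tau\ell}$. The second tends to one if $j=j'$. If $j\ne j'$, it is smaller than any power of $\omega$, by \eqref{eq:fan}. Also $|1-e^{i\Psi_j}|\le C\delta_K$.

Let $\mathsf m'_j$ be the probability measure obtained by multiplying $\mathsf m_j$ by the weight for $j'=j$ and normalizing. We claim that $h$ can be chosen so that
\begin{equation}\label{eq:lower}
\Big|\int(1-e^{i\Psi_j})\,d\mathsf m'_j\Big|\ge c\,\omega\,\delta_K
\end{equation}
for at least $J_0/7$ indices $j$. For $s\ge1/2$, this holds for all $h$ and $j$ by \eqref{eq:Psi} and Lemma \ref{lem:chord}(iii). For $s<1/2$ the phase is large, and we average in the frequency, as is also done in \cite{QXZ}. As a function of $h^{-1}$, the phase $\Psi_j$ has first derivative of size at least $c\omega K^{-2s}$ and second derivative at most $CK^{-1-2s}$. Hence $\operatorname{Av}e^{i\Psi_j}=O(K^{2s-1})$. So the mean over $h$ and $j$ of $\int(1-\cos\Psi_j)\,d\mathsf m'_j\in[0,2]$ tends to one. On a set of $h^{-1}$ of relative measure at least $1/4$, its mean over $j$ is then at least $1/2$. For such $h$ it is at least $1/4$ for at least $J_0/7$ indices. This set of $h$ meets the set in Lemma \ref{lem:illum}, which proves the claim.

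Keep only the indices that satisfy \eqref{eq:lower}, and put $\cL_j:=\cL_j^\circ/\cL_j^\circ\cH(X_j,Y_j)$. Choose $\eta$ so small that $e^{-\tau\eps/2}=K^{-\gamma\eps/2}$ is below a sufficiently high power of $\omega$. Then the denominator has modulus at least $\omega^C\delta_Ke^{-\tau\ell}$. Consequently $\|\cL_j\|\le K^3$, and \eqref{eq:sep} holds.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:wave} and \ref{thm:harm}}
It suffices to consider the countably many cases in which $M_0$ and $M$ are integers and $Q$ is a finite union of closed rational balls. By Propositions \ref{prop:random} and \ref{prop:sep}, we may then assume \eqref{eq:key} with $\delta(K)=K^{-\eta}$. Given $q_1\ne q_2$, let $K\ge K_0$ be the least integer with $2K^{-\eta}\le\|q_1-q_2\|_{L^\infty}$. With $F:=\cM_{q_1}-\cM_{q_2}$, we have
\begin{equation}\label{eq:final}
\|q_1-q_2\|_{L^\infty}\le CK^{-\eta},\qquad|F(\lambda)|\ge K^{-3\beta}\quad\text{for some }\lambda\in\mathcal Z_K.
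\end{equation}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:wave}}]
If $T\le K$, the first inequality in \eqref{eq:final} suffices. Otherwise, let $\kappa=\sqrt\lambda$, so that $\im\kappa\ge K^{s-1}/3$. By \eqref{eq:data}, $|y_{q_1}-y_{q_2}|\le C(1+t^2)$. Taking the Laplace transform of \eqref{eq:wave} gives
\[
|F(\lambda)|=\frac{|\kappa|^3}2\Big|\int_0^\infty e^{i\kappa t}(y_{q_1}-y_{q_2})\,dt\Big|\le CK^4\|y_{q_1}-y_{q_2}\|_{L^\infty(0,T)}+Ce^{-K^s/10}.
\]
After increasing $K_0$, we obtain $K^{-3\beta-4}\le C\|y_{q_1}-y_{q_2}\|_{L^\infty(0,T)}$. Together with \eqref{eq:final}, this proves \eqref{eq:main1}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:harm}}]
As before, we may assume that $\kappa\ge3K$. The function $F$ is the Cauchy transform of a real measure whose total variation is bounded by $2\|b\|\|\tilde b\|$. It therefore belongs to the Smirnov class, and
\[
\log|F(\lambda)|\le\int_\R\log|F|\,d\varpi,
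\]
where $\varpi$ is the harmonic measure of the upper half-plane at $\lambda$. The density of $\varpi$ is at most $K$, and $\varpi([0,9K^{2s}])\ge1/2$. The weak type bound $|\{x\in\R:|F(x)|>t\}|\le C/t$ gives $\int_{|F|>1}|F|^{1/2}dx\le C$. Apply Jensen's inequality to $\log^+|F|$ on $\R$, and to $\log\min\{1,|F|\}$ on $[0,9K^{2s}]$. This gives $|F(\lambda)|\le CK^C\mathcal E(\kappa)^{1/2}$. Together with \eqref{eq:final}, this proves \eqref{eq:main2}.
\end{proof}

\section{Global uniqueness for the local counterpart}\label{sec:spec}

In this section $H_q=-\Delta+q$ with the Dirichlet condition, and admissibility means \eqref{eq:adm1} only. By extending the potentials, we may assume that they lie in $\cQ(Q,m,M)$, where $Q$ is a large ball. The spectrum determines
\[
\mathcal T_q(\lambda):=\operatorname{Tr}(H_q-\lambda)^{-n-1}.
\]
Let $\tau_0:=1+\sqrt M$. Let $\cD_q(\Omega)$ be the function $k\mapsto\mathcal T_q(k^2)$ on the line $\im k=\tau_0$, with the norm $\sup|k|^{-2n-12}|\cdot|$. For $\im k\ge\tau_0$, the resolvent at $k^2$ has norm at most $C|k|^2$ from $H^{-1}$ to $H^1_0$. The embedding $H^1_0\subset L^2$ belongs to the Schatten class of order $n+1$. Pulling back as in Section \ref{sec:forward} therefore gives (D1) and (D2). It also shows that the derivatives with respect to the domain are holomorphic and polynomially bounded in $\im k\ge\tau_0$.

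Let $G(x,y)$ be the kernel of $(H_q-\lambda)^{-1}$. For distinct $x,y\in\p\Omega$, put $\cN_q(x,y):=\p_{\nu(x)}\p_{\nu(y)}G(x,y)$. By Hadamard's formula for the eigenvalues, the first variation of $\mathcal T_q$ is
\[
\frac1{n!}\int_{\p\Omega}X_\nu(x)\,\big(\p_{\nu(x)}\p_{\nu(x')}\p_\lambda^{n+1}G\big)(x,x')\big|_{x'=x}\,dS(x).
\]
By Hadamard's formula for the Green function, the variation of $G(x,x')$ in the direction $Y$ is $\int Y_\nu(y)\p_{\nu(y)}G(x,y)\p_{\nu(y)}G(x',y)\,dS(y)$. Hence, if $X$ and $Y$ have disjoint supports,
\begin{equation}\label{eq:Tvar}
D^2\mathcal T_q(X,Y)=\frac1{n!}\,\p_\lambda^{n+1}\iint X_\nu(x)Y_\nu(y)\,\cN_q(x,y)^2\,dS(x)\,dS(y).
\end{equation}

Fix $\omega_0>0$, and let $[x_0,y_0]$ be a chord as in Lemma \ref{lem:chord}. In contrast to the previous sections, $\omega$ is now a constant, and $\tau=\gamma\log K$ with $\gamma$ \emph{large}.

\begin{lem}\label{lem:green}
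Let $x,y\in\p\Omega$ be near $x_0,y_0$, and let $|\re k-K|\le K/2$ and $|\im k-\tau|\le1$. For $\gamma$ large, at $\lambda=k^2$,
\[
\cN_q(x,y)=\mathsf c_0\,k^{\frac{n+1}2}e^{ik|x-y|}\Big(1+\frac{\mathsf c_1}k+\frac1{2ik}\int_{[x,y]}q+O(K^{-2})\Big).
\]
Here $\mathsf c_0(x,y)$ and $\mathsf c_1(x,y)$ are bounded in $C^1$ and independent of $q$, and $|\mathsf c_0|\ge c$.
\end{lem}

\begin{proof}
This is the classical reflection construction, cf.\ \cite{GM}. We give the argument to show that it is uniform and uses only $C(n)$ derivatives. Write the resolvent as the Laplace transform of the wave group. Finite speed of propagation and local elliptic estimates show that $G$ and its low order derivatives are $O(K^Ce^{-\tau|x-y|})$ away from the diagonal. They also show that
\begin{equation}\label{eq:agmon}
|\nabla(H_q-k^2)^{-1}F(y)|\le K^C\sup_{x'}e^{-\tau|x'-y|}|F(x')|,\qquad C=C(n).
\end{equation}

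Consider a segment $[x',y]$ on a ray from a point $x\ne x'$. Assume that it lies in $\Omega$ until it meets $\p\Omega$ transversally at $y$. Put $\phi:=|\cdot-x|$. Suppose that $u$ solves the homogeneous Dirichlet problem near the segment, and that $u$ and $\nabla u$ are $O(K^Ce^{-\tau\phi})$ there. Suppose also that near $x'$ it has a geometrical optics expansion $e^{ik\phi}(\sum_{l<l_0}k^{-l}a_l+O(K^{-l_0}))$.

Continue the $a_l$ along the rays by the transport equations. Subtract the reflected wave with the same boundary values, cut off to a small neighborhood of $y$, and call the result $\tilde u$. Multiply $u-\tilde u$ by a cutoff to a thin tube around the segment, starting near $x'$. The product satisfies the Dirichlet condition. Its image under $H_q-k^2$ is $O(K^{C-l_0}e^{-\tau\phi})$, apart from terms on the side of the tube and on the cutoff of the reflected wave. These terms are $O(K^Ce^{-\tau\phi'})$, where $\phi'$ is the incident or the reflected phase, and on their supports $\phi'+|\cdot-y|\ge|x-y|+c$. By \eqref{eq:agmon},
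\[
\p_\nu u(y)=\p_\nu\tilde u(y)+O\big((K^{C-l_0}+K^{C-c\gamma})e^{-\tau|x-y|}\big).
\]
The leading term of $\p_\nu\tilde u$ is $2ik\,\p_\nu\phi\,e^{ik\phi}a_0$. In the next term the potential enters only through $a_1$. The derivative of $a_1/a_0$ along the rays is $q/2i$ plus a term independent of $q$.

Apply this first to the Green function with its pole near the midpoint of the chord, starting from the Hadamard parametrix \cite[Section 17.4]{Hor} and moving toward $x$. By the symmetry of $G$, we get an expansion of $\p_{\nu(x)}G(\cdot,x)$ near the midpoint. It can be differentiated, by interpolation with the bounds above, so its coefficients satisfy the transport equations. Apply the argument once more to this function, moving toward $y$. Taking $l_0=l_0(n)$ and then $\gamma$ large proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:spec}}]
We show that, for large $K$, every pair with $\|q_1-q_2\|_{L^\infty(\Omega)}\ge\omega_0$ is $J$-separated with $J=\lceil K^{1/1000}\rceil$. Proposition \ref{prop:random} with $\eta=1/1000$ and $\delta(K)=\omega_0$, applied to countably many $M_0$, $M$ and $\omega_0$, then proves the theorem.

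Take the chords of Lemma \ref{lem:chord} with $\rho=K^{-1/20}$. For a bump function $\psi\ge0$ with $\psi(0)=1$, define the gratings
\[
X_j:=e^{2iK\theta_j\cdot x}\psi(K^{2/3}(x-x_0))\nu(x_0),\qquad Y_j:=e^{-2iK\theta_j\cdot y}\psi(K^{2/3}(y-y_j))\nu(y_j).
\]
Let $\im k=\tau$ and $|k-K|\le K^{1/5}$. By \eqref{eq:Tvar}, Lemma \ref{lem:green} and Cauchy's estimates, the kernel of $\cH$ on the supports is
\[
k^{-1}e^{2ik|x-y|}\big(\mathsf c(x,y)+O(K^{-1})\big).
\]
Here $\mathsf c$ is Lipschitz, and $|\mathsf c|\ge c$ by Lemma \ref{lem:chord}(iii). On $\supp X_{j'}\times\supp Y_{j''}$ we have
\[
2k|x-y|=2K\theta_{j''}\cdot(y-x)+2(k-K)\ell_{j''}+O(K^{-1/3}).
\]
After multiplying by the gratings, the oscillation that remains is $e^{2iK(\theta_{j'}-\theta_{j''})\cdot x}$. For $j'\ne j''$, its tangential frequency is at least $cK^{19/20}$, by \eqref{eq:fan} and transversality. Therefore
\begin{equation}\label{eq:H3}
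\cH(X_{j'},Y_{j''})=K^{-1-4(n-1)/3}\,\mathsf c_{j''}\,e^{2i(k-K)\ell_{j''}}\big(\delta_{j'j''}+O(K^{-1/3})\big),
\end{equation}
where the constants $|\mathsf c_j|$ are bounded above and below.

Choose $\varphi\in C_c^\infty(-1,1)$ with $\varphi(0)=1$, and put
\[
\cL_jF:=\frac{K^{1+4(n-1)/3}}{2\pi\mathsf c_jK^{1/10}}\int_{\im k=\tau_0}F(k)\,e^{-2i(k-K)\ell_j}\,\hat\varphi\big(K^{-1/10}(k-K)\big)\,dk.
\]
Its norm is at most $K^{C_1}$, where $C_1=C_1(n)$ does not depend on $\gamma$. To evaluate it on $\cH$, shift the contour to $\im k=\tau$. The part $|k-K|>K^{1/5}$ is smaller than any power of $K$, by the decay of $\hat\varphi$. On the rest use \eqref{eq:H3}, noting that $\tau|\ell_j-\ell_{j''}|\le1$. This gives
\[
\cL_j\cH(X_{j'},Y_{j''})=\frac{\mathsf c_{j''}}{\mathsf c_j}\,\delta_{j'j''}\,\varphi\big(2K^{1/10}(\ell_{j''}-\ell_j)\big)+O(K^{-1/3}).
\]
By \eqref{eq:fan}, the first term is $\delta_{jj'}\delta_{jj''}$. This proves \eqref{eq:sep}.
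\end{proof}

\section{Exponential instability in the ball}\label{sec:ball}

The proof uses angular oscillations, as in Mandache's work \cite{Man}.

\begin{proof}[Proof of Theorem~{\rm\ref{thm:ball}}]
Let $\vartheta$ be the polar angle in the $(x_1,x_2)$-plane. Choose a nonzero $0\le\psi\in C_c^\infty(B_{1/2})$ that is independent of $\vartheta$ and vanishes near $x_1=x_2=0$. Put
\[
q_{1,2}:=cl^{-m}\psi\,(1\pm\cos l\vartheta).
\]
Expand $b=\sum b_j$ and $\tilde b=\sum\tilde b_j$ in the modes $e^{ij\vartheta}$. By analyticity, $\|b_j\|+\|\tilde b_j\|\le Ce^{-c|j|}$. Let $\Phi$ be a function bounded on the two spectra. Both operators commute with the rotation by $2\pi/l$. So, for $|j|,|j'|<l/2$, the pairings $\la\Phi(H_{q_{1,2}})b_j,\tilde b_{j'}\ra$ vanish unless $j+j'=0$. In that case the two pairings are equal, because the rotation by $\pi/l$ exchanges $q_1$ and $q_2$. Hence
\[
|\la(\Phi(H_{q_1})-\Phi(H_{q_2}))b,\tilde b\ra|\le Ce^{-cl}\sup|\Phi|.
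\]
By \eqref{eq:data}, this gives the bound for $y_{q_1}-y_{q_2}$. It also shows that $\cM_{q_1}-\cM_{q_2}$ is the Cauchy transform of a measure of total variation at most $Ce^{-cl}$. Its modulus therefore exceeds $e^{-cl/2}$ only on a real set of measure at most $Ce^{-cl/2}$. This gives the bound for $\mathcal E(\kappa)$, with a smaller $c$. Taking $T=\kappa=e^{cl/4}$ and letting $l\to\infty$ contradicts \eqref{eq:main1} and \eqref{eq:main2}.
\end{proof}

\appendix

\section{An estimate related to the forward problem}\label{app}

The following lemma expresses the absence of waves bound to the boundary.

\begin{lem}\label{lem:app}
For each $\delta>0$ there is $C_\delta$ such that, for small $h$ and all $u\in\wt H^s(\Omega)$,
\[
\|(L-1)u\|_{-s}\le\delta\|u\|_s+C_\delta\|(L-1)u\|_{-s,\Omega}.
\]
\end{lem}

\begin{proof}
We first treat a half-space. By scaling and a tangential Fourier transform, it suffices to prove the inequality for $L_p$ on $\R_+$, uniformly in $p\ge0$, with the weights $(1+p^2+\xi^2)^{\pm s/2}$. For $p\ge2$ it follows from coercivity. Suppose that it fails for $p\le2$. Then there are $p_j\to p$ and unit vectors $u_j\in\wt H^s(\R_+)$ such that $(L_{p_j}-1)u_j$ tends to zero in $H^{-s}(\R_+)$ but stays away from zero in $H^{-s}(\R)$.

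Any weak limit $u$ solves $(L_p-1)u=0$ in $\R_+$. Test this equation against the right translates of $\bar u$. We find that the Fourier transform of the real integrable function $((p^2+\xi^2)^s-1)|\hat u|^2$ vanishes on a half-line, and hence everywhere. So $u=0$, and $u_j\to0$ in $L^2_{\rm loc}$.

Put $\Theta_\Lambda:=\Theta(\cdot/\Lambda)$. The singular integral form of $L_p$ and the Cauchy--Schwarz inequality show that $[L_p,\Theta_\Lambda]:H^s\to H^{-s}$ has norm $O(\Lambda^{-s})$, uniformly in $p\le2$. Thus $\limsup_j\|(L_{p_j}-1)\Theta_\Lambda u_j\|_{H^{-s}(\R)}\le C\Lambda^{-s}$. Also $(1-\Theta_\Lambda)u_j\to0$ in $L^2$, so the coercivity of $L_p+1$ gives $\limsup_j\|(1-\Theta_\Lambda)u_j\|_{H^s}\le C\Lambda^{-s}$. For large $\Lambda$ this is a contradiction.

In a small ball centered on $\p\Omega$, the boundary can be flattened by a volume preserving shear whose derivative is close to the identity. This changes the form of $L-1$, and the norms, by an arbitrarily small relative amount, uniformly in $h$. So the inequality holds with $2\delta$ for functions supported in sufficiently small boundary balls. For functions supported in a fixed interior ball it is immediate. Finally, take a finite partition $\sum\varrho_j^2=1$ of $\R^n$, subordinate to such balls near $\overline\Omega$. As $h\to0$, the commutators of $\varrho_j$ with $L$ and with $\la hD\ra^{\pm s}$ tend to zero in the relevant operator norms. Summing the squares of the inequalities for $\varrho_ju$ proves the lemma.
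\end{proof}

\begin{thebibliography}{INUW14}

\bibitem[BN23]{BN} J.~P. Borthagaray and R.~H. Nochetto. Besov regularity for the Dirichlet integral fractional Laplacian in Lipschitz domains. \emph{J. Funct. Anal.} 284, 2023.

\bibitem[CS98]{CS} Z.-Q. Chen and R.~Song. Estimates on Green functions and Poisson kernels for symmetric stable processes. \emph{Math. Ann.} 312, 1998.

\bibitem[CT73]{CT} J.~M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34, 1973.

\bibitem[CTV06]{CTV} K.~Costello, T.~Tao, and V.~Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Math. J.} 135, 2006.

\bibitem[CdHS24]{CdHS} G.~Covi, M.~de Hoop, and M.~Salo. Geometrical optics for the fractional Helmholtz equation and applications to inverse problems. arXiv:2412.14698.

\bibitem[DFW21]{DFW} S.~M. Djitte, M.~M. Fall, and T.~Weth. A generalized fractional Pohozaev identity and applications. arXiv:2112.10653.

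\bibitem[DS23]{DS} S.~M. Djitte and F.~Sueur. A few representation formulas for solutions of fractional Laplace equations. arXiv:2309.09114.

\bibitem[DF97]{DF} C.~Draeger and M.~Fink. One-channel time reversal of elastic waves in a chaotic 2D-silicon cavity. \emph{Phys. Rev. Lett.} 79, 1997.

\bibitem[ERT84]{ERT} G.~Eskin, J.~Ralston, and E.~Trubowitz. On isospectral periodic potentials in $\R^n$. \emph{Comm. Pure Appl. Math.} 37, 1984.

\bibitem[FK20]{FK} A.~Feizmohammadi and Y.~Kian. Global recovery of a time-dependent coefficient for the wave equation from a single measurement. arXiv:2002.11598.

\bibitem[GRSU20]{GRSU} T.~Ghosh, A.~R\"uland, M.~Salo, and G.~Uhlmann. Uniqueness and reconstruction for the fractional Calder\'on problem with a single measurement. \emph{J. Funct. Anal.} 279, 2020.

\bibitem[GSU20]{GSU} T.~Ghosh, M.~Salo, and G.~Uhlmann. The Calder\'on problem for the fractional Schr\"odinger equation. \emph{Anal. PDE} 13, 2020.

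\bibitem[GK80]{GK} V.~Guillemin and D.~Kazhdan. Some inverse spectral results for negatively curved 2-manifolds. \emph{Topology} 19, 1980.

\bibitem[GM79]{GM} V.~Guillemin and R.~Melrose. The Poisson summation formula for manifolds with boundary. \emph{Adv. Math.} 32, 1979.

\bibitem[HLO10]{HLO} T.~Helin, M.~Lassas, and L.~Oksanen. An inverse problem for the wave equation with one measurement and the pseudorandom noise. arXiv:1011.2527.

\bibitem[H\"or85]{Hor} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem[HK99]{HK} B.~R. Hunt and V.~Yu. Kaloshin. Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces. \emph{Nonlinearity} 12, 1999.

\bibitem[HSY92]{HSY} B.~R. Hunt, T.~Sauer, and J.~A. Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.} 27, 1992.

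\bibitem[INUW14]{INUW} V.~Isakov, S.~Nagayasu, G.~Uhlmann, and J.-N. Wang. Increasing stability of the inverse boundary value problem for the Schr\"odinger equation. \emph{Contemp. Math.} 615, 2014.

\bibitem[KT61]{KT} A.~N. Kolmogorov and V.~M. Tikhomirov. $\varepsilon$-entropy and $\varepsilon$-capacity of sets in functional spaces. \emph{Amer. Math. Soc. Transl. (2)} 17, 1961.

\bibitem[KLW22]{KLW} P.-Z. Kow, Y.-H. Lin, and J.-N. Wang. The Calder\'on problem for the fractional wave equation: uniqueness and optimal stability. \emph{SIAM J. Math. Anal.} 54, 2022.

\bibitem[Kwa11]{Kw} M.~Kwa\'snicki. Spectral analysis of subordinate Brownian motions on the half-line. \emph{Studia Math.} 206, 2011.

\bibitem[LTZ24]{LTZ} Y.-H. Lin, T.~Tyni, and P.~Zimmermann. Optimal Runge approximation for nonlocal wave equations and unique determination of polyhomogeneous nonlinearities. arXiv:2408.13869.

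\bibitem[Man01]{Man} N.~Mandache. Exponential instability in an inverse problem for the Schr\"odinger equation. \emph{Inverse Problems} 17, 2001.

\bibitem[NSU88]{NSU} A.~Nachman, J.~Sylvester, and G.~Uhlmann. An $n$-dimensional Borg--Levinson theorem. \emph{Comm. Math. Phys.} 115, 1988.

\bibitem[PT87]{PT} J.~P\"oschel and E.~Trubowitz. \emph{Inverse Spectral Theory}. Academic Press, 1987.

\bibitem[QXZ26]{QXZ} D.~Qiu, X.~Xu, and Y.~Zhao. Increasing stability for the inverse potential problem of the fractional Helmholtz equation. arXiv:2611.04749.

\bibitem[ROS14]{RoS} X.~Ros-Oton and J.~Serra. The Dirichlet problem for the fractional Laplacian: regularity up to the boundary. \emph{J. Math. Pures Appl.} 101, 2014.

\bibitem[RS18]{RS18} A.~R\"uland and M.~Salo. Exponential instability in the fractional Calder\'on problem. \emph{Inverse Problems} 34, 2018.

\bibitem[RS20]{RS20} A.~R\"uland and M.~Salo. The fractional Calder\'on problem: low regularity and stability. \emph{Nonlinear Anal.} 193, 2020.

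\end{thebibliography}

\end{document}
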